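# Acceleration without triangle scaling: $\tilde O(1/k^2)$ rates for D-optimal design, Poisson likelihood and channel capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanzely, Richtárik and Xiao observed $O(k^{-2})$ convergence of accelerated Bregman methods on D-optimal design, Poisson inverse problems and relative-entropy regression, but had no a priori guarantee. Relative smoothness alone cannot give one, even for the entropy kernel. We prove that all three problems can be accelerated in the worst case. After a logarithmic warm start, their iteration, run with the entropy kernel, a small lower bound on the coordinates and a logarithmic gain, reaches accuracy $\varepsilon$ in $\tilde O(\varepsilon^{-1/2})$ gradient evaluations. No condition number or polynomial factor in the dimension appears, and the solution may lie on the boundary. In particular, $O(\varepsilon^{-1/2}\log(n/\varepsilon))$ iterations suffice for a $(1+\varepsilon)$-approximate John ellipsoid, a log-optimal portfolio, or the capacity of a classical or classical-quantum channel. The previous bounds of this kind were of order $1/\varepsilon$. For Poisson likelihood and relative-entropy regression, we prove a lower bound for all deterministic first-order methods that matches up to the logarithm.

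## 1. Introduction

### 1.1 The question and the best known results

If a convex function is smooth relative to a kernel $h$, the Bregman gradient method converges at rate $O(1/k)$ [BDX11, BBT17, LFN18]. Hanzely, Richtárik and Xiao [HRX21] proposed the accelerated Bregman proximal gradient method (ABPG). Its rate is $O(k^{-\gamma})$, where $\gamma$ is the triangle scaling exponent of the Bregman distance. For the kernels used in their three applications, this gives no acceleration. They observed the rate $k^{-2}$ in experiments, and asked whether particular combinations of objective and kernel admit rates better than $1/k$.

For whole relative smoothness classes, the known answers are negative. Dragomir, Taylor, d'Aspremont and Bolte [DTAB22] proved that $1/k$ is optimal for general kernels. Aguirre and Ostrovskii [AO26] proved an $\Omega(1/k)$ lower bound for the entropy kernel on the simplex.

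For the concrete problems, consider guarantees that hold on every instance and depend only polylogarithmically on the dimension. To our knowledge, the best ones are the following. Here $n$ is the number of variables and $m$ is the dimension of the design vectors.

| Problem | Method | Iterations |
|---|---|---|
| Channel capacity | Blahut–Arimoto [Ari72, Bla72, RISB21] | $O(\varepsilon^{-1}\log n)$ |
| Poisson likelihood, log-optimal portfolio | EM, Cover's method [SV82, Cov84, Ius92, Zha22] | $O(\varepsilon^{-1}\log n)$ |
| D-optimal design, John ellipsoid | Multiplicative method [CCLY19] | $O(\varepsilon^{-1}\log (n/m))$ |

Chu and Li [CL26] give a recent unified treatment of multiplicative methods, again with rate $\tilde O(1/k)$ for portfolios and designs.

Faster rates have come with other dependencies. Interior-point and cutting-plane methods have iteration bounds polynomial in the dimension. The $O(k^{-2})$ bounds of [HRX21, YTT26] involve constants determined by the trajectory, and the sufficient condition for their boundedness in [YTT26] assumes an interior minimizer. The high-accuracy John ellipsoid bounds of [LYJGH26] assume nondegeneracy and contain instance-dependent terms.

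### 1.2 New results

Vector inequalities, products, maxima and exponentials are coordinatewise. Write $|x|=\sum_i x_i$, and let $\Delta$ be the probability simplex in $\mathbb R^n$, $n\ge2$. Put
$$\mathrm{KL}(u,z)=\sum_i\big(u_i\log(u_i/z_i)-u_i+z_i\big).$$

**Definition.** A convex $C^2$ function $f:\mathbb R^n_{++}\to\mathbb R$ is *admissible* if every partial derivative $\partial_i f$ is concave and coordinatewise nondecreasing, and one of the following holds for all $x>0$ and $t>0$:

- *logarithmic type:* $f(tx)=f(x)-\log t$ and $\nabla f(x)<0$;
- *entropic type:* $f(tx)=tf(x)+|x|\,t\log t$.

Let $f^*$ be the infimum of $f$ over the positive points of $\Delta$. For such a point $p$, define the computable certificate
$$\operatorname{gap}(p)=\langle\nabla f(p),p\rangle-\min_i\partial_if(p).$$
Convexity gives $f(p)-f^*\le\operatorname{gap}(p)$.

**Theorem 1.** Let $f$ be admissible, let $\Gamma=\operatorname{gap}(\mathbf 1/n)$, and let $0<\varepsilon\le1$. A deterministic algorithm finds a positive $p\in\Delta$ with $\operatorname{gap}(p)\le\varepsilon$ using
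$$O\!\left(\frac1{\sqrt\varepsilon}\,\log\frac{n(1+\Gamma)}{\varepsilon}\right)$$
gradient evaluations and $O(n)$ further operations per evaluation. The implied constant is absolute. For the logarithmic type, $\Gamma\le n-1$.

**Corollary 2.** Each of (a)–(c) takes $O(\varepsilon^{-1/2}\log(n/\varepsilon))$ gradient evaluations. In (b) and (d), $A\in\mathbb R_+^{m\times n}$ has no zero row or column, $b>0$ and $c\ge0$.

**(a) D-optimal design and John ellipsoid.** Given nonzero $v_1,\dots,v_n$ spanning $\mathbb R^m$, find $p\in\Delta$ with
$$\max_i\; v_i^\top\Big(\sum_jp_jv_jv_j^\top\Big)^{-1}v_i\le(1+\varepsilon)m .$$
The log-determinant is then within $m\varepsilon$ of its maximum. One gradient is one leverage-score computation.

**(b) Poisson inverse problems.** Minimize $\mathrm{KL}(b,Ax)+\langle c,x\rangle$ over $x\ge0$ to additive error $\varepsilon|b|$. Likewise, for positive weights $w_j$ summing to one, minimize $-\sum_jw_j\log(Ap)_j$ over $\Delta$ to error $\varepsilon$. This covers log-optimal portfolios and maximum-likelihood mixture weights.

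**(c) Capacity.** Compute the capacity of a classical or classical-quantum channel with $n$ inputs to additive error $\varepsilon$, with certified upper and lower bounds.

**(d) Relative-entropy regression.** Scale the variables so that the columns of $A$ sum to one. Then $\mathrm{KL}(Ax,b)+\langle c,x\rangle$ can be minimized over $x\ge0$ to error $\varepsilon|b|$ within the bound of Theorem 1, where
$$\Gamma\le\log(mn)+\log(b_{\max}/b_{\min})+\max_ic_i.$$

The exponent in Theorem 1 is optimal for both types. Call one product $Ax$ followed by one product $A^\top y$ a *round*. The vectors $x,y$ are arbitrary and may be chosen adaptively.

**Theorem 3.** Let $T\ge1$ and $n=2(T+1)(T+2)$. Consider any deterministic algorithm that is given $w\in\Delta$, accesses $A$ through $T$ rounds, and outputs $p\in\Delta$. There are a doubly stochastic $n\times n$ matrix $A$ and a positive $w\in A\Delta$ for which
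$$\min\{\mathrm{KL}(w,Ap),\ \mathrm{KL}(Ap,w)\}\ \ge\ \frac1{128(T+1)^2}.$$

Both objectives have minimum zero, and one round computes the value and gradient of either. So the bound applies to every deterministic first-order method.

### 1.3 The two ideas

The analysis in [HRX21] discards a Bregman divergence of the objective between two of its iterates, $x_k$ and $y_k$. We show that this term pays for the failure of triangle scaling, provided no coordinate of the mirror iterate $z_k$ more than doubles in one step (Lemma 7). The key fact is that the Hessian has nonnegative entries.

We then show that no coordinate ever more than doubles. The averaged iterate $x_k$ can shrink only slowly, so a partial derivative can become negative only slowly. A very negative derivative must therefore have been negative for many steps. During those steps it would have pushed a coordinate of $z_k$ beyond what the Lyapunov function allows.

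We use the entropy kernel throughout, including for the two problems where [HRX21] use Burg's entropy.

Several ingredients have precedents. The discarded term is also retained in [GP23, YTT26]. One-sided invariants are familiar from positive linear programming [AO15], and nonnegativity gives scale-free acceleration for least squares in [DLPS22]. Concavity of the gradient is the "negative curvature" condition of [NT16]. Obtaining a certificate by telescoping logarithms and applying Jensen's inequality follows [CCLY19, Zha22]. The lower bound adapts the block-supported resisting oracle that Diakonikolas and Kornowski [DK26] introduced for packing and covering programs.

## 2. The algorithm and a general theorem

The core result needs no homogeneity. Let $F:\mathbb R^n_{++}\to\mathbb R$ be convex and $C^2$, with Hessian $H$ and finite infimum $F^*$. Write $v_-=\max\{-v,0\}$. Assume that, for some $L>0$ and all $x,x'>0$:

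- **(A1)** All entries of $H(x)$ are nonnegative.
- **(A2)** If $x'\ge tx$ and $0<t\le1$, then $H(x')\preceq t^{-2}H(x)$.
- **(A3)** $H(x)x\le L\mathbf 1+(\nabla F(x))_-$.

We take a starting point $x^\circ$ and positive numbers $R,\rho$ such that
$$
\begin{gathered}
\inf_{x>0,\ |x|\le R}F(x)=F^*,\qquad |x^\circ|\le R,\qquad x^\circ\ge \frac R\rho\mathbf 1,\\
F(x^\circ)-F^*\le LR,\qquad \nabla F(x^\circ)\ge-\frac L2\mathbf 1 .
\end{gathered}\tag{1}
$$
Lemma 8 below enforces the last condition in logarithmically many steps.

For an even integer $N$, set
$$\Lambda=\log(\rho N^3),\qquad r=\lceil4\Lambda\rceil+4,\qquad K=12r,\qquad \delta=x^\circ/N^2 .$$
Since $\rho\ge1$, we have $K\ge48$. It is convenient to start the iteration counter at $K$.

**Algorithm.** Set $x_K=z_K=x^\circ$. For $k=K,\dots,N-1$, put $\theta_k=2/k$ and $a_k=k/(2KL)$, and compute
$$
\begin{aligned}
y_k&=(1-\theta_k)x_k+\theta_kz_k,\\
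z_{k+1}&=\max\{\delta,\ z_k\exp(-a_k\nabla F(y_k))\},\\
x_{k+1}&=(1-\theta_k)x_k+\theta_kz_{k+1}.
\end{aligned}
$$

The point $z_{k+1}$ minimizes $\langle\nabla F(y_k),z\rangle+\theta_kLK\cdot\mathrm{KL}(z,z_k)$ over $z\ge\delta$. So this is the ABPG iteration on the set $\{x\ge\delta\}$, with $\gamma=2$ and constant gain $K$, started at $\theta=2/K$.

**Theorem 4.** Assume (A1)–(A3), (1) and $N\ge4K$. Then
$$F(x_N)-F^*\le\frac{2K^2LR}{N^2}=O\!\left(\frac{LR\log^2(\rho N)}{N^2}\right).$$
Moreover, let the weights $\omega_k$, $N/2\le k<N$, be proportional to $k$ and sum to one. Put $\bar y=\sum_k\omega_ky_k$ and $\varepsilon_N=101K^2L/N^2$. Then
$$
\nabla F(\bar y)\ge-\varepsilon_N\mathbf 1,\qquad
F(\bar y)-F^*\le\varepsilon_NR,\qquad
\sum_k\omega_k\langle\nabla F(y_k),y_k\rangle\le\varepsilon_NR. \tag{2}
$$

Replacing $F$ by $F/L$, **we assume $L=1$ from now on.** Write
$$D(x,y)=F(x)-F(y)-\langle\nabla F(y),x-y\rangle .$$

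## 3. A replacement for triangle scaling

**Lemma 5.** Each $\partial_iF$ is concave and coordinatewise nondecreasing. Moreover, $\nu_i(x):=1+(\partial_iF(x))_-$ satisfies
$$x'\ge tx,\quad 0<t\le1\quad\Longrightarrow\quad\nu_i(x')\le\nu_i(x)/t. \tag{3}$$

*Proof.* Monotonicity is (A1). By (A2) with $t=1$, the function $x\mapsto F(x+v)-F(x)$ is concave for every $v\ge0$. Taking limits of difference quotients shows that $\partial_iF$ is concave.

Let $\xi(s)=e^{-s}x$. The derivative of $-\partial_iF(\xi(s))$ is $(H(\xi)\xi)_i$, which lies in $[0,\nu_i(\xi)]$ by (A1) and (A3). So the locally Lipschitz function $s\mapsto\log\nu_i(\xi(s))$ has derivative at most $1$ almost everywhere. This gives $\nu_i(tx)\le\nu_i(x)/t$. Monotonicity gives $\nu_i(x')\le\nu_i(tx)$. ∎

**Lemma 6.** Let $M$ be symmetric and positive semidefinite, with nonnegative entries. Let $x,z>0$, $d\in\mathbb R^n$ and $Q=\sum_id_i^2/z_i$. Then
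$$d^\top Md\le\|Mz\|_\infty\, Q. \tag{4}$$
If $-z\le d\le z$, then also
$$d^\top Md\le(z-x)^\top M(z-x)+2\|Mx\|_\infty\, Q. \tag{5}$$

*Proof.* Put $t_i=|d_i|/z_i$. Then $d^\top Md\le\sum_{ij}M_{ij}z_iz_jt_it_j$, and (4) follows from $t_it_j\le(t_i^2+t_j^2)/2$.

For (5), put $w_i=t_i^2z_i$, so that $\sum_i w_i=Q$. Since $0\le t_it_j\le1$,
$$t_it_j\le2t_it_j-t_i^2t_j^2\le t_i^2+t_j^2-t_i^2t_j^2 .$$
Therefore
$$d^\top Md\le2w^\top Mz-w^\top Mw=\big[2w^\top M(z-x)-w^\top Mw\big]+2w^\top Mx .$$
The bracket is at most $(z-x)^\top M(z-x)$ because $M\succeq0$. The last term is at most $2\|Mx\|_\infty Q$. ∎

**Lemma 7.** Let $x,z>0$, $0<z^+\le2z$, $0<\theta\le1/24$ and $\nabla F(x)\ge-\mathbf 1$. Put $y=(1-\theta)x+\theta z$ and $x^+=(1-\theta)x+\theta z^+$. Then
$$D(x^+,y)\le(1-\theta)D(x,y)+36\,\theta^2\,\mathrm{KL}(z^+,z). \tag{6}$$

No bound on the ratios $z_i/x_i$ is assumed.

*Proof.* Let $d=z^+-z$, so $-z\le d\le z$, and let $Q=\sum_i d_i^2/z_i$. For $0\le\tau<1$, put
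$$\xi_\tau=y+\tau(x-y)=\big(1-\theta(1-\tau)\big)x+\theta(1-\tau)z,\qquad M_\tau=H(\xi_\tau).$$
Taylor's formula gives
$$
\begin{aligned}
D(x,y)&=\theta^2\int_0^1(1-\tau)\,(z-x)^\top M_\tau(z-x)\,\mathrm d\tau,\\
D(x^+,y)&=\theta^2\int_0^1(1-\tau)\,d^\top H(y+\tau\theta d)\,d\;\mathrm d\tau .
\end{aligned}
$$

Since $\xi_\tau\ge(1-\theta)x$ and $\nu_i(x)\le2$, (A3) and (3) give $M_\tau\xi_\tau\le\frac2{1-\theta}\mathbf 1$. By (A1), it follows that
$$\|M_\tau x\|_\infty\le\frac2{(1-\theta)^2},\qquad\|M_\tau z\|_\infty\le\frac2{(1-\theta)\,\theta\,(1-\tau)} .$$

Next,
$$y+\tau\theta d\ge(1-\theta)x+\theta(1-\tau)z\ge(1-\theta)\xi_\tau .$$
So (A2) gives
$$H(y+\tau\theta d)\preceq\frac{M_\tau}{(1-\theta)^2}\preceq(1-\theta)M_\tau+\frac{3\theta}{(1-\theta)^2}M_\tau .$$
Apply (5) to the first summand and (4) to the second:
$$d^\top H(y+\tau\theta d)\,d\le(1-\theta)(z-x)^\top M_\tau(z-x)+\frac{4Q}{1-\theta}+\frac{6Q}{(1-\theta)^3(1-\tau)} .$$
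Multiplying by $\theta^2(1-\tau)$ and integrating yields
$$D(x^+,y)-(1-\theta)D(x,y)\le\Big(\frac2{1-\theta}+\frac6{(1-\theta)^3}\Big)\theta^2Q\le9\theta^2Q .$$
Finally, $\mathrm{KL}(z^+,z)\ge\sum_id_i^2/(2\max\{z_i,z_i^+\})\ge Q/4$. ∎

## 4. Proof of Theorem 4

Write
$$e_k=F(x_k)-F^*\ge0,\qquad\ell_k(u)=F(y_k)+\langle\nabla F(y_k),u-y_k\rangle,$$
$$V_k(u)=\frac{(k-1)^2}{4K}\,e_k+\mathrm{KL}(u,z_k).$$
We prove by induction that, for $K\le k\le N$,
$$\nabla F(x_k)\ge-\frac Kk\,\mathbf 1 . \tag{7}$$
This holds at $k=K$ by (1). In Steps 1–3, fix $K<k\le N$ and assume (7) at all indices $K\le j<k$.

### Step 1. The Lyapunov inequality

Let $K\le j<k$. Since $y_j\ge(1-2/j)x_j$, (3) and (7) give
$$a_j\,(\partial_iF(y_j))_-\le\frac j{2K}\left(\frac{1+K/j}{1-2/j}-1\right)=\frac{K+2}{2K(1-2/j)}\le\frac{K+2}{2(K-2)}<\log2 .$$
As $z_j\ge\delta$, it follows that $z_{j+1}\le2z_j$. Also $\theta_j\le1/24$ and $\nabla F(x_j)\ge-\mathbf 1$, so Lemma 7 applies. Because $\ell_j$ is affine,
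$$
\begin{aligned}
F(x_{j+1})&=(1-\theta_j)\big(F(x_j)-D(x_j,y_j)\big)+\theta_j\ell_j(z_{j+1})+D(x_{j+1},y_j)\\
&\le(1-\theta_j)F(x_j)+\theta_j\ell_j(z_{j+1})+36\theta_j^2\,\mathrm{KL}(z_{j+1},z_j).
\end{aligned}\tag{8}
$$

The vector $a_j\nabla F(y_j)+\log(z_{j+1}/z_j)$ is nonnegative, and it vanishes in every coordinate where $z_{j+1}$ exceeds $\delta$. So its inner product with $z_{j+1}-u$ is nonpositive for every $u\ge\delta$. This is the usual three-point inequality:
$$a_j\ell_j(z_{j+1})+\mathrm{KL}(z_{j+1},z_j)\le a_j\ell_j(u)+\mathrm{KL}(u,z_j)-\mathrm{KL}(u,z_{j+1}).$$

Subtract $F^*$ in (8) and multiply by $a_j/\theta_j=j^2/(4K)$. Use $36a_j\theta_j=36/K\le1$ and $j(j-2)\le(j-1)^2$. The result is
$$V_{j+1}(u)\le V_j(u)+a_j\big(\ell_j(u)-F^*\big)\qquad\text{for all }u\ge\delta. \tag{9}$$

### Step 2. Bounds on the error and on the mirror iterate

Choose $v>0$ with $|v|\le R$ and $F(v)-F^*\le R/N^2$. Let $u=(1-N^{-2})v+N^{-2}x^\circ$. Then $u\ge\delta$ and $|u|\le R$. By (1),
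$$\ell_j(u)-F^*\le F(u)-F^*\le\frac{2R}{N^2},\qquad\mathrm{KL}(u,x^\circ)\le R\log\rho+R .$$
Sum (9), using $\sum_ja_j\le N^2/(4K)$ and $K/12=r\ge\log\rho+2$:
$$V_k(u)\le\frac{KR}4+R\log\rho+2R\le\frac{KR}3 .$$

The inequality $\mathrm{KL}(u,z/2)\ge0$ is equivalent to $|z|\le2\,\mathrm{KL}(u,z)+2|u|\log2$. Hence
$$e_k\le\frac{4K^2R}{3(k-1)^2},\qquad|z_k|\le KR. \tag{10}$$

In particular, $z_k\le K\rho N^2\delta\le e^\Lambda\delta$. For any $K\le l\le k$, the update rule and $z_l\ge\delta$ also give
$$z_k\ge\delta\exp\Big(-\sum_{j=l}^{k-1}a_j\nabla F(y_j)\Big).$$
Therefore
$$\sum_{j=l}^{k-1}a_j\nabla F(y_j)\ge-\Lambda\mathbf 1\qquad(K\le l\le k). \tag{11}$$
Both (10) and (11) use (7) only at indices smaller than $k$.

### Step 3. Closing the induction

Fix a coordinate $i$ and write $h_j=\partial_iF(x_j)$. Suppose, for a contradiction, that $h_k<-K/k$.

*The derivative was already negative during the preceding $r$ steps.* Let $\max\{K,k-r\}\le j\le k$. Since $k-r\ge11k/12$,
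$$x_k\ge\prod_{l=j}^{k-1}\Big(1-\frac2l\Big)x_j\ge\Big(1-\frac{2r}{k-r}\Big)x_j\ge\Big(1-\frac{5r}{2k}\Big)x_j .$$
By (3) and $K=12r\le k$,
$$\nu_i(x_j)>\Big(1-\frac{5r}{2k}\Big)\Big(1+\frac Kk\Big)\ge1+\frac{7r}k .$$
Thus
$$h_j<-\frac{7r}k\qquad\big(\max\{K,k-r\}\le j\le k\big). \tag{12}$$
If $k\le13r$, then (12) applies to $j=K$ and gives $h_K<-7/13$, contrary to (1). So $k>13r$. The index $k_0=k-r$ then satisfies $k_0>K$ and $k_0/k>12/13$.

*Passing from the points $x_j$ to the query points $y_j$.* For $j>K$, eliminating $z_j$ from the updates gives
$$y_j=x_j+\frac{j-3}j\,(x_j-x_{j-1}).$$
A concave function lies below the extension of any of its chords. Hence $\partial_iF(y_j)\le h_j+\frac{j-3}j(h_j-h_{j-1})$, that is,
$$j\,\partial_iF(y_j)\le(j-1)h_j+\big[(j-2)h_j-(j-3)h_{j-1}\big].$$
Sum over the $r-1$ indices $k_0<j<k$. The brackets telescope:
$$\sum_{j=k_0+1}^{k-1}j\,\partial_iF(y_j)\le\sum_{j=k_0+1}^{k-1}(j-1)h_j+(k-3)h_{k-1}-(k_0-2)h_{k_0}.$$

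By (12), each term $(j-1)h_j$ is at most $-7rk_0/k<-K/2$, and $h_{k-1}<0$. By the induction hypothesis, $-(k_0-2)h_{k_0}\le K$. Dividing by $2K$ gives
$$\sum_{j=k_0+1}^{k-1}a_j\,\partial_iF(y_j)\le-\frac{r-1}4+\frac12=-\frac{r-3}4<-\Lambda .$$
This contradicts (11).

So (7), (10) and (11) hold for all $K<k\le N$, and (9) holds for all $K\le j<N$. Taking $k=N$ in (10) proves the bound on $F(x_N)$.

### Step 4. The certificate

Sums in this step run over $N/2\le k<N$. Let $S=\sum_ka_k$. Then $S\ge N^2/(8K)$ and $\omega_k=a_k/S$.

*First inequality in (2).* Concavity of the partial derivatives, (11) and $\Lambda\le K/48$ give
$$\nabla F(\bar y)\ge\sum_k\omega_k\nabla F(y_k)\ge-\frac\Lambda S\mathbf 1\ge-\frac{K^2}{N^2}\mathbf 1 .$$

*Second inequality.* Fix $k$ in the range and put $\theta=\theta_{k-1}$. For $0\le t\le2$, let
$$x(t)=x_{k-1}+t(x_k-x_{k-1})=(1-t\theta)x_{k-1}+t\theta z_k>0,$$
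and let $\varphi(t)=F(x(t))-F^*\ge0$. For $s\le t$ we have $x(t)\ge(1-2\theta)x(s)$. So (A2) gives $\varphi''(t)\le2\varphi''(s)$.

Consider the second difference
$$\sigma(t)=\varphi(t+1)-2\varphi(t+\tfrac12)+\varphi(t)=\int_0^{1/2}\!\!\int_0^{1/2}\varphi''(t+\alpha+\beta)\,\mathrm d\alpha\,\mathrm d\beta .$$
Both $\sigma(\frac12)$ and $\sigma(1)$ are at most $2\sigma(0)\le2(\varphi(0)+\varphi(1))$. Hence
$$\varphi(2)=3\varphi(1)-2\varphi(\tfrac12)+2\sigma(\tfrac12)+\sigma(1)\le9e_k+6e_{k-1}.$$
By (10) and $N\ge192$, both $e_k$ and $e_{k-1}$ are at most $6K^2R/N^2$. Since $y_k=x(t)$ for some $t\in[1,2]$, convexity gives
$$F(y_k)-F^*\le\frac{90K^2R}{N^2}. \tag{13}$$
The same bound holds at $\bar y$ by convexity.

*Third inequality.* Use (9) with $u=\delta$. Since $\delta\le z_{N/2}$, we have $\mathrm{KL}(\delta,z_{N/2})\le|z_{N/2}|$. So (10) gives $V_{N/2}(\delta)\le4KR/3$.

Put $\lambda=N^{-2}$. Then $\ell_k(\delta)=(1-\lambda)\ell_k(0)+\lambda\ell_k(x^\circ)$ and $\ell_k(x^\circ)\le F^*+R$. Therefore
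$$\ell_k(\delta)-F^*\le(1-\lambda)\big(F(y_k)-F^*-\langle\nabla F(y_k),y_k\rangle\big)+\lambda R .$$
Sum (9), and use $V_N(\delta)\ge0$ and (13):
$$\sum_k\omega_k\langle\nabla F(y_k),y_k\rangle\le\frac{90K^2R}{N^2}+\frac1{1-\lambda}\Big(\frac{4KR}{3S}+\lambda R\Big)\le\frac{101K^2R}{N^2}.$$
This completes the proof of Theorem 4. ∎

## 5. Proof of Theorem 1

We first show how to enforce the gradient condition in (1).

**Lemma 8.** Let $F$ satisfy (A1)–(A3) with $L=1$. Let $q>0$, and suppose $F(x)\le F(q)$ implies $|x|\le R$. Starting at $x=q$, repeatedly multiply by $3/2$ all coordinates with $\partial_iF(x)<-1/2$. After at most $\log_{3/2}(R/\min_iq_i)$ updates, this stops at a point $x^\circ\ge q$ with $F(x^\circ)\le F(q)$ and $\nabla F(x^\circ)\ge-\frac12\mathbf 1$.

*Proof.* Let $\xi$ lie on the segment from $x$ to its update, so that $x\ge\frac23\xi$. For every modified coordinate, (3) gives $\nu_i(\xi)\ge\frac23\nu_i(x)>1$, and hence $\partial_iF(\xi)<0$. Thus $F$ decreases, and all iterates satisfy $|x|\le R$.

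Partial derivatives never decrease during the process. So a coordinate modified in some update was modified in all earlier ones. This bounds the number of updates. ∎

Now let $f$ be admissible. Differentiating the homogeneity relations gives the following identities.

| | Logarithmic type | Entropic type |
|---|---|---|
| $\nabla f(tx)$ | $\nabla f(x)/t$ | $\nabla f(x)+(\log t)\mathbf 1$ |
| $\nabla^2f(tx)$ | $t^{-2}\nabla^2f(x)$ | $t^{-1}\nabla^2f(x)$ |
| $\langle\nabla f(x),x\rangle$ | $-1$ | $f(x)+\sum_ix_i$ |
| $\nabla^2f(x)x$ | $-\nabla f(x)$ | $\mathbf 1$ |

Monotonicity of the partial derivatives gives (A1). For $v\ge0$, the function
$$x\mapsto f(x+v)-f(x)=\int_0^1\langle\nabla f(x+sv),v\rangle\,\mathrm ds$$
is concave, so $\nabla^2f(x+v)\preceq\nabla^2f(x)$. Together with the second row of the table, this gives (A2). Adding a linear function preserves both properties.

For the logarithmic type, write $g=-\nabla f>0$. Then $\operatorname{gap}(p)=\max_ig_i(p)-1$. The identity $\langle g(p),p\rangle=1$ gives $\Gamma\le n-1$.

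### Stage 1. Constant accuracy by classical methods

Let $T=\lceil\log_2n\rceil$ and $p^0=\mathbf 1/n$. We find a positive $\hat p\in\Delta$ with $f(\hat p)-f^*\le1$.

*Entropic type.* Inequality (4) with $z=x$ gives $\nabla^2f(x)\preceq\operatorname{diag}(1/x)$. So $f$ is $1$-smooth relative to the entropy. For such functions, the Bregman gradient method $p^{t+1}\propto p^t\exp(-\nabla f(p^t))$ satisfies $f(p^T)-f(u)\le\mathrm{KL}(u,p^0)/T$ for all positive $u\in\Delta$ [BBT17, LFN18]. Since $\mathrm{KL}(u,p^0)\le\log n$, we can take $\hat p=p^T$.

*Logarithmic type.* Following [CCLY19, Zha22], iterate $p^{t+1}=p^tg(p^t)\in\Delta$ and take $\hat p=\frac1T\sum_{t<T}p^t$. Fix $i$ and put $\alpha_t=g_i(p^t)$. Then $\prod_{t<T}\alpha_t=np_i^T\le n$.

By homogeneity, $g_i(\alpha_tp^t)=1$. Apply convexity of $g_i$ to the points $\alpha_tp^t$, with weights proportional to $1/\alpha_t$, and use homogeneity again. This gives
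$$g_i(\hat p)\le\Big(\frac1T\sum_{t<T}\frac1{\alpha_t}\Big)^{-1}\le\Big(\prod_{t<T}\alpha_t\Big)^{1/T}\le2 .$$
Hence $\operatorname{gap}(\hat p)\le1$.

For both types, set $q=(\Gamma\hat p+p^0)/(1+\Gamma)\in\Delta$. Then
$$f(q)-f^*\le2,\qquad q\ge\frac{\mathbf 1}{n(1+\Gamma)} .$$

### Stage 2. Passing to the orthant

Write $x=sp$ with $s=|x|$ and $p\in\Delta$.

*Logarithmic type.* Put $F(x)=f(x)+|x|$. Then $H(x)x=\mathbf 1-\nabla F(x)$, so (A3) holds with $L=1$. Also $F^*=f^*+1$ and
$$F(sp)-F^*=\big(f(p)-f^*\big)+(s-1-\log s).$$
Thus $F(q)-F^*\le2$, and $F(x)\le F(q)$ implies $|x|\le5$.

*Entropic type.* Put $F(x)=f(x)-(1+f(q))|x|$. The constant $1+f(q)=\langle\nabla f(q),q\rangle$ costs one gradient. Then $H(x)x=\mathbf 1$, so (A3) holds with $L=1$. Also
$$F(sp)=s\big(f(p)-f(q)-1+\log s\big).$$
Thus $F(q)=-1$ and $F^*=-e^{f(q)-f^*}\in[-e^2,-1]$. Moreover, $F(x)\le F(q)$ implies $|x|\le e^3$.

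In both cases, Lemma 8 produces a point $x^\circ$ satisfying (1) with
$$R=21,\qquad\rho=21n(1+\Gamma).$$
Stages 1 and 2 use $O(\log\rho)$ gradients.

### Stage 3. Acceleration

Put $\eta=\varepsilon/3$. Since $K=O(\log(\rho N))$, there is an even
$$N=O\big(\varepsilon^{-1/2}\log(\rho/\varepsilon)\big)$$
with $N\ge4K$ and $21\varepsilon_N\le\eta$. Run the algorithm of Section 2, put $s=|\bar y|$, and return $p=\bar y/s$.

The function $x\mapsto\langle\nabla F(x),x\rangle$ equals $|x|-1$ for the logarithmic type and $F(x)+|x|$ for the entropic type. It is convex in both cases. So (2) gives
$$\nabla F(\bar y)\ge-\eta\mathbf 1,\qquad F(\bar y)\le F^*+\eta,\qquad\langle\nabla F(\bar y),\bar y\rangle\le\eta .$$

*Logarithmic type.* Here $s\le1+\eta$ and $g(p)=s(\mathbf 1-\nabla F(\bar y))\le(1+\eta)^2\mathbf 1$. So $\operatorname{gap}(p)\le3\eta=\varepsilon$.

*Entropic type.* Here
$$s=\langle\nabla F(\bar y),\bar y\rangle-F(\bar y)\ge-\eta s+1-\eta,$$
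so $s\ge1/2$. The vectors $\nabla F(\bar y)$ and $\nabla f(p)$ differ by a multiple of $\mathbf 1$. Therefore
$$\operatorname{gap}(p)=\langle\nabla F(\bar y),p\rangle-\min_i\partial_iF(\bar y)\le\frac\eta s+\eta\le\varepsilon .$$
This proves Theorem 1. ∎

## 6. Proof of Corollary 2

We use standard facts about positive definite matrices [Bha97]. The maps $X\mapsto-X^{-1}$ and $X\mapsto\log X$ are operator monotone and operator concave. The functions $-\log\det X$ and $\operatorname{tr}(X\log X)$ are convex.

**(a)** Let $M(x)=\sum_ix_iv_iv_i^\top$ and $f=-\frac1m\log\det M$. Then $\partial_if=-\frac1mv_i^\top M^{-1}v_i$ is negative, concave and nondecreasing. So $f$ is admissible of logarithmic type. The stated inequality is exactly $\operatorname{gap}(p)\le\varepsilon$.

**(b)** The function $f(x)=-\sum_jw_j\log(Ax)_j$ has $\partial_if=-\sum_jw_jA_{ji}/(Ax)_j$. So it is admissible of logarithmic type.

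For the Poisson problem, rescale the variables so that $A^\top\mathbf 1+c=|b|\mathbf 1$, and take $w=b/|b|$. The objective becomes $|b|\,(f(x)+|x|)$ plus a constant. On every ray it is minimized at $|x|=1$, so the claim follows.

**(c)** Let $W_1,\dots,W_n$ be the output density matrices, which are diagonal for a classical channel. Restrict to the support of their sum. Put $M(x)=\sum_ix_iW_i$ and
$$f(x)=\operatorname{tr}\big(M(x)\log M(x)\big)-\sum_ix_i\operatorname{tr}(W_i\log W_i).$$
Then $\partial_if=1-S(W_i\|M)$, where $S(W\|M)=\operatorname{tr}W(\log W-\log M)$. This is concave and nondecreasing in $x$, so $f$ is admissible of entropic type.

On $\Delta$, the function $-f$ is the mutual information, or the Holevo quantity in the quantum case. Its maximum is the capacity $C$. We have
$$-f(p)\le C\le-f(p)+\operatorname{gap}(p)=\max_iS\big(W_i\|M(p)\big).$$
Finally, $M(\mathbf 1/n)\succeq W_i/n$ and $-f(\mathbf 1/n)\ge0$ give $\Gamma\le\log n$.

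**(d)** Let $f(x)=\sum_j(Ax)_j\log((Ax)_j/b_j)+\langle c,x\rangle$. Then
$$\partial_if(x)=1+c_i+\sum_jA_{ji}\log\big((Ax)_j/b_j\big),$$
so $f$ is admissible of entropic type. The regression objective is $f(x)-|x|+|b|$. On the ray through $p\in\Delta$, it is minimized at $x=e^{-f(p)}p$, with value $|b|-e^{-f(p)}$.

The objective is nonnegative, so $e^{-f^*}\le|b|$. The error at this $x$ is therefore
$$e^{-f^*}-e^{-f(p)}\le|b|\,\big(f(p)-f^*\big)\le\varepsilon|b|.$$
Finally, $A_{ji}/n\le(A\mathbf 1/n)_j\le1$ implies
$$-\log(mn)\le\sum_jA_{ji}\log(A\mathbf 1/n)_j\le0.$$
This bounds the spread of the partial derivatives at $\mathbf 1/n$ and gives the stated bound on $\Gamma$. ∎

## 7. Proof of Theorem 3

Put $J=T+1$ and $s=2(J+1)$, so that $n=Js$. Split the coordinates into $J$ blocks of size $s$. Call a vector *good for block $j$* if it is supported on that block, has entries in $[-1,1]$, is orthogonal to $\mathbf 1$, and has squared Euclidean norm $s/2$.

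Given at most $J$ vectors, each block has a good vector orthogonal to all of them. To see this, intersect the cube $[-1,1]^s$ with the at most $J+1$ homogeneous linear constraints. A vertex of this nonempty polytope has at least $s-J-1=s/2$ entries equal to $\pm1$. Scale it down to the required norm.

**The instances.** Let $A_0$ have all entries equal to $1/(2s)$ in the blocks $(j,j)$ and $(j,j-1)$, with block indices modulo $J$, and zeros elsewhere. It is doubly stochastic, and both $A_0$ and $A_0^\top$ annihilate good vectors.

For vectors $u_j,v_j$ good for block $j$, and $v_0=0$, put
$$A=A_0+\frac1{2s}\sum_{j=1}^Ju_j(v_j-v_{j-1})^\top .$$
This matrix is nonnegative and doubly stochastic. The point $p^*=(\mathbf 1+\sum_jv_j)/n$ lies in $\Delta$, and
$$w:=Ap^*=\frac{\mathbf 1+u_1/4}{n}>0 .$$

**The resisting oracle.** Fix $u_1$, and give $w$ to the algorithm. In round $t=1,\dots,T$, respond as follows.

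1. On the query $x_t$, choose $v_t$ orthogonal to $x_1,\dots,x_t$. Return
$$A_0x_t+\frac1{2s}\sum_{j\le t}\langle v_j-v_{j-1},x_t\rangle\,u_j .$$
2. On the query $y_t$, choose $u_{t+1}$ orthogonal to $y_1,\dots,y_t$. Return
$$A_0^\top y_t+\frac1{2s}\sum_{j\le t}\langle u_j,y_t\rangle\,(v_j-v_{j-1}).$$

When the algorithm outputs $p$, choose $v_J$ orthogonal to $x_1,\dots,x_T$ and $p$.

Each answer uses only vectors already chosen. Since $v_j\perp x_t$ for $j\ge t$ and $u_j\perp y_t$ for $j>t$, the answers equal $Ax_t$ and $A^\top y_t$ for the final matrix $A$.

**The error.** Let $\zeta=\sum_ju_j$. Then $\|\zeta\|_\infty\le1$ and
$$A^\top\zeta=\frac14\sum_j(v_j-v_{j-1})=\frac{v_J}4 .$$
Hence
$$\|w-Ap\|_1\ge\langle\zeta,A(p^*-p)\rangle=\frac14\langle v_J,p^*\rangle=\frac1{8J}.$$
Both $w$ and $Ap$ are probability vectors. By Pinsker's inequality, both relative entropies are at least $\frac12\|w-Ap\|_1^2\ge1/(128J^2)$. ∎

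## 8. Scope

The results assume exact gradients and real arithmetic, and the constants have not been optimized. The applications allow linear regularizers, including $\ell_1$. General composite terms and matrix-valued variables are not treated. The lower bound concerns deterministic methods for Poisson likelihood and relative-entropy regression. We do not claim a separate lower bound for D-optimal design or channel capacity. Whether the logarithmic factor in Theorem 1 can be reduced remains open.

## References

- [AO15] Z. Allen-Zhu, L. Orecchia. Using optimization to break the epsilon barrier: a faster and simpler width-independent algorithm for solving positive linear programs in parallel. SODA, 2015.
- [AO26] J. M. Aguirre, D. M. Ostrovskii. Entropy-smooth convex optimization cannot be accelerated. arXiv:2607.27476.
- [Ari72] S. Arimoto. An algorithm for computing the capacity of arbitrary discrete memoryless channels. *IEEE Trans. Inform. Theory*, 1972.
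- [BBT17] H. H. Bauschke, J. Bolte, M. Teboulle. A descent lemma beyond Lipschitz gradient continuity. *Math. Oper. Res.*, 2017.
- [BDX11] B. Birnbaum, N. R. Devanur, L. Xiao. Distributed algorithms via gradient descent for Fisher markets. EC, 2011.
- [Bha97] R. Bhatia. *Matrix Analysis*. Springer, 1997.
- [Bla72] R. E. Blahut. Computation of channel capacity and rate-distortion functions. *IEEE Trans. Inform. Theory*, 1972.
- [CCLY19] M. B. Cohen, B. Cousins, Y. T. Lee, X. Yang. A near-optimal algorithm for approximating the John ellipsoid. COLT, 2019.
- [CL26] C.-N. Chu, Y.-H. Li. Multiplicative gradient method for log-homogeneous optimization: a unified mirror-descent framework. arXiv:2610.16335.
- [Cov84] T. M. Cover. An algorithm for maximizing expected log investment return. *IEEE Trans. Inform. Theory*, 1984.
- [DK26] J. Diakonikolas, G. Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805.
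- [DLPS22] J. Diakonikolas, C. Li, S. Padmanabhan, C. Song. A fast scale-invariant algorithm for non-negative least squares with non-negative data. NeurIPS, 2022.
- [DTAB22] R.-A. Dragomir, A. B. Taylor, A. d'Aspremont, J. Bolte. Optimal complexity and certification of Bregman first-order methods. *Math. Program.*, 2022.
- [GP23] D. H. Gutman, J. F. Peña. Perturbed Fenchel duality and first-order methods. *Math. Program.*, 2023.
- [HRX21] F. Hanzely, P. Richtárik, L. Xiao. Accelerated Bregman proximal gradient methods for relatively smooth convex optimization. *Comput. Optim. Appl.*, 2021. arXiv:1808.03045.
- [Ius92] A. N. Iusem. A short convergence proof of the EM algorithm for a specific Poisson model. *Braz. J. Probab. Stat.*, 1992.
- [LFN18] H. Lu, R. M. Freund, Y. Nesterov. Relatively smooth convex optimization by first-order methods, and applications. *SIAM J. Optim.*, 2018.
- [LYJGH26] X. Li, J. Yu, J. Jiang, J. Gao, A. Han. Beyond averaging in John ellipsoid approximation: high-accuracy algorithms in the leverage-score model. arXiv:2606.20082.
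- [NT16] Y. Nesterov, L. Tunçel. Local superlinear convergence of polynomial-time interior-point methods for hyperbolicity cone optimization problems. *SIAM J. Optim.*, 2016.
- [RISB21] N. Ramakrishnan, R. Iten, V. B. Scholz, M. Berta. Computing quantum channel capacities. *IEEE Trans. Inform. Theory*, 2021.
- [SV82] L. A. Shepp, Y. Vardi. Maximum likelihood reconstruction for emission tomography. *IEEE Trans. Med. Imaging*, 1982.
- [YTT26] Y. Yamashita, S. Takahashi, A. Takeda. Accelerated Bregman proximal gradient methods from dual geometric perspectives. arXiv:2609.34773.
- [Zha22] R. Zhao. The generalized multiplicative gradient method for a class of convex optimization problems over symmetric cones. arXiv preprint, first version 2022.
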